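\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,xspace,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}[section]
\newcommand{\gmr}{MR$(G,\mathbb{R})$\xspace}
\newcommand{\imr}{MR$(G,\mathbb{R}_{\ge0})$\xspace}
\newcommand{\dmc}{\textsf{DAG-MULTICUT}\xspace}
\newcommand{\mmsa}{\textsf{MMSA}\xspace}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\fp}{fp}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\mass}{mass}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Polynomial Hardness of Approximating Metric Repair on Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Measured distances often violate the triangle inequality. The \emph{graph metric repair} problem of Fan, Gilbert, Raichel, Sonthalia, and Van Buskirk asks for the fewest edge weights of a graph that must be changed to remove all violations. They gave an $O(n)$-approximation and, assuming the Unique Games Conjecture (UGC), ruled out constant factors.

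We prove that for an absolute constant $c>0$, both the general and the increase only versions are NP-hard to approximate within $n^{c}$. This holds even when every broken cycle has deficit exactly one. The reduction from 3SAT is deterministic and self-contained, and does not use the PCP theorem. It also gives polynomial factor NP-hardness for minimum monotone satisfying assignment and for multicut in directed acyclic graphs. Finally, for integer weights in $\{1,\dots,L+1\}$, where the known bounds were $\Omega(\sqrt L)$ and $L+1$, we show that the best possible ratio is exactly $L$, assuming UGC and $\mathrm{NP}\not\subseteq\mathrm{BPP}$.
\end{abstract}

\section{Introduction}

Algorithms for clustering, embedding, and proximity search rely on the triangle inequality, which observed distances need not obey. Gilbert and Jain~\cite{GJ} and Fan, Raichel, and Van Buskirk~\cite{FRV} proposed restoring it by editing as few distances as possible. Fan et al.~\cite{FGRSV} extended this to data in which only some pairs are observed, giving the \emph{Graph Metric Repair} problem:
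\begin{quote}
In an undirected graph with positive edge weights, change as few weights as possible so that every edge becomes a shortest path between its endpoints.
\end{quote}

On complete graphs, Cohen-Addad et al.~\cite{CFLM} gave an $O(\log n)$-approximation, and kernels are studied in~\cite{BLL}. Much less is known on general graphs. The algorithm of~\cite{FGRSV} has ratio equal to the length of the longest broken cycle, which can be $n$. Their lower bounds are inherited from undirected multicut~\cite{CKKRS} and length bounded cut~\cite{Lee}, and exclude constant factors under UGC. Cohen-Addad et al.\ singled out a subpolynomial ratio as a major challenge. Etgar, Gilbert, and Tucker-Foltz~\cite{EGT} recently studied the exact complexity on restricted graph classes, but we know of no stronger inapproximability result than that of~\cite{FGRSV}.

Our proof passes through two other problems. For directed multicut, Chuzhoy and Khanna~\cite{CK} proved hardness within $2^{\Omega(\log^{1-\eps}n)}$ unless $\mathrm{NP}\subseteq\mathrm{ZPP}$, and their work gives a polynomial factor under the sliding scale conjecture (see~\cite{DHK}). For minimum monotone satisfying assignment, almost polynomial factors were shown in~\cite{ABMP,DS}, and the PCP of Dinur, Harsha, and Kindler~\cite{DHK} gives $n^{1/(\log\log n)^{O(1)}}$. See~\cite{GLRZ} for the parameterized version. We obtain polynomial factors for both problems assuming only $\mathrm P\ne\mathrm{NP}$. Our formulas have unbounded depth, and we make no claim about the sliding scale conjecture itself.

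\step{Contributions and Results:}
\begin{itemize}[nosep]
\item Our main result is that general and increase only graph metric repair are NP-hard to approximate within $n^c$, for an absolute constant $c>0$ (Theorem~\ref{thm:main}). Thus the best polynomial time ratio is $n^{\Theta(1)}$ unless $\mathrm P=\mathrm{NP}$.
\item We reduce minimum monotone satisfying assignment to acyclic multicut, and that to metric repair, losing only a constant factor (Section~\ref{sec:transition}). We then prove polynomial hardness for the first problem directly from 3SAT (Section~\ref{sec:hard}).
\item The number $\kappa$ of distinct deficits of broken cycles is $1$ in our instances. Fan et al.\ state an $O(\kappa\log n)$-approximation and ask if the dependence on $\kappa$ can be removed. Unless $\mathrm P=\mathrm{NP}$ it cannot, and the stated bound itself needs correcting (Remark~\ref{rem:kappa}).
\item For integer weights in $\{1,\dots,L+1\}$ and fixed $L\ge2$, we raise the $\Omega(\sqrt L)$ hardness under UGC to $L-\eps$, using a randomized reduction, and give a matching $L$-approximation (Section~\ref{sec:bounded}).
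\end{itemize}

\section{Preliminaries}

\subsection{Notation and problem definition}

Let $G=(V,E,w)$ be a simple undirected graph with $n$ vertices and positive weights. A cycle is \textbf{broken} if one edge, its \textbf{heavy} edge, outweighs all of the other, \textbf{light}, edges together. The excess is the cycle's \textbf{deficit}. A \textbf{regular cover} is an edge set meeting every broken cycle, and a \textbf{light cover} is one meeting every broken cycle in a light edge. Logarithms are base $2$.

\begin{problem}[Graph metric repair]
In \gmr, change the fewest weights so that no broken cycle remains. In \imr, do the same using only increases.
\end{problem}

\begin{problem}[\dmc]
Given a simple directed acyclic graph and pairs $(s_i,t_i)$ of distinct vertices, delete the fewest arcs so that no $t_i$ is reachable from its $s_i$.
\end{problem}

\begin{problem}[\mmsa]
Given a formula $\Phi$ built from variables, AND gates, and OR gates, find the least number $\opt(\Phi)$ of variables that must be set to true to satisfy it.
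\end{problem}

\subsection{Previous results}

\begin{theorem}[\cite{FGRSV}]\label{thm:old}
The optimum of \gmr is the least size of a regular cover, and that of \imr is the least size of a light cover. A cover can be turned into a repair in polynomial time. If all broken cycles have at most $L$ light edges, the two problems have approximation algorithms with ratios $L+1$ and $L$, respectively.
\end{theorem}

The next two results are used only in Section~\ref{sec:bounded}. A proof of UGC has recently been announced~\cite{UG}, but we keep it as an explicit hypothesis there.

\begin{theorem}[\cite{KR}]\label{thm:vc}
Assuming UGC, for fixed $L\ge2$ and $\eps>0$ it is NP-hard to approximate the vertex cover number of an $L$-uniform hypergraph within $L-\eps$.
\end{theorem}

\begin{theorem}[\cite{LU}]\label{thm:girth}
For every prime power $\Delta$ and odd $r\ge3$, there is an explicit $\Delta$-regular graph with $2\Delta^r$ vertices and girth at least $r+5$.
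\end{theorem}

\section{Transitioning from Formulas to Metric Repair}\label{sec:transition}

\subsection{Reducing \dmc to metric repair}

Weights can force short paths in an undirected graph to follow a topological order.

\begin{theorem}\label{thm:dag}
From a \dmc instance one can build in polynomial time a graph $G$ for which both \gmr and \imr have the same optimum as that instance. The weights are integers in $\{1,\dots,n\}$, and every broken cycle has deficit $1$.
\end{theorem}
\begin{proof}
Let $A$ be the arc set, and rank the vertices $1,2,\dots$ in topological order. For every pair $i$ and $1\le j\le|A|+1$, add a vertex $s_{ij}$ of rank $0$ and an arc from $s_{ij}$ to $s_i$. Turn each arc into an edge whose weight is the difference of the ranks of its ends. Finally, add \emph{demand} edges $s_{ij}t_i$ of weight $\operatorname{rank}(t_i)+1$.

Any path weighs at least the rank difference of its ends. Equality holds exactly when, read from its lower end, it is a directed path of arcs. As weights are integers, the broken cycles are therefore exactly the demand edges $s_{ij}t_i$ together with a directed path from $s_{ij}$ to $t_i$, and each has deficit $1$. So every multicut is a light cover, and both optima are at most $|A|$. Conversely, consider a regular cover with at most $|A|$ edges. For each $i$ it avoids both edges at some $s_{ij}$, so it meets every directed path from $s_i$ to $t_i$.
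\end{proof}

\subsection{Reducing \mmsa to \dmc}

Given $\Phi$, form a directed network $\mathcal N$ with a source and a sink as follows. An occurrence of a variable is an arc labeled by that variable, OR is series composition, and AND is parallel composition. By induction, a set $X$ of variables satisfies $\Phi$ if and only if every source-sink path has a label in $X$. By duplicating arcs, we may assume the number $M$ of arcs is a power of two. There are at most $M+1$ nodes.

The difficulty is that one variable labels many arcs, while a cut pays for each arc separately. The key insight is:
\begin{enumerate}[label=(\roman*),series=insights]
\item Place a copy of every variable at every point of a grid, and confine each demand pair to a line. Different lines through a point can then use the same copy for different arcs of $\mathcal N$.
\end{enumerate}
Confining paths by means of directions in convex position is a known device; see Hesse~\cite{Hesse} and the related labeling scheme of Chuzhoy and Khanna~\cite{CK}.

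Let $Q=(8M^2)^4$, $T=4MQ^2$, and $H=TQ^2$. Identify $\{0,\dots,Q-1\}$ with the field $\F_Q$, and the arcs of $\mathcal N$ with $\F_2^{\log M}$, in any way. Fix a surjective $\F_2$-linear map $\pi:\F_Q\to\F_2^{\log M}$.

A \emph{point} is a pair $(t,r)$ with \emph{column} $t\in\{0,\dots,T-1\}$ and $r\in\{0,\dots,2H-1\}^2$. A \emph{line} is a pair $(\sigma,\beta)$ with $\sigma\in\{0,\dots,Q-1\}$ and $\beta\in\{0,\dots,H-1\}^2$. It has direction $\gamma_\sigma=(\sigma,\sigma^2)\in\mathbb Z^2$ and is incident to the $T$ points $(t,\beta+t\gamma_\sigma)$. A point lies on at most one line of each direction. There are $\Pi=4H^2T$ points and $\Pi Q/4$ incidences.

Write $t=jQ^2+u'Q+u$ with $0\le u,u'<Q$. The columns with a given $j$ form a \emph{slab}. There are $4M$ slabs, each with $I=Q^3H^2$ incidences. An incidence of a line $(\sigma,\beta)$ in column $t$ gets the \emph{color} $\chi(\sigma,t)=\pi(\sigma uu')$, with the product taken in $\F_Q$. Thus a color is an arc of $\mathcal N$.

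\begin{lemma}\label{lem:mix}
Let $\mathcal A$ be a set of lines and $\mathcal B$ a set of points in one slab. If there are at least $I/(2M)$ incidences between them, then every color appears among these incidences.
\end{lemma}
\begin{proof}
For a character $\xi$ of $\F_2^{\log M}$, let $\Sigma_\xi$ be the sum of $\xi(\chi)$ over these incidences. Color $e$ appears $\frac1M\sum_\xi\xi(e)\Sigma_\xi$ times, and the trivial character contributes at least $I/(2M^2)$. So it suffices to show $|\Sigma_\xi|<I/(2M^2)$ for nontrivial $\xi$.

Let $f_\sigma$ and $g_t$ be the indicator functions on $\mathbb Z^2$ of $\{\beta:(\sigma,\beta)\in\mathcal A\}$ and $\{r:(t,r)\in\mathcal B\}$. By Parseval's identity,
\[
\Sigma_\xi=\int_{[0,1]^2}\sum_{\sigma,t}\overline{\hat f_\sigma(\theta)}\,B_\theta(\sigma,t)\,\hat g_t(\theta)\,d\theta,
\qquad
B_\theta(\sigma,t)=\xi(\chi(\sigma,t))\exp\bigl(2\pi \mathrm i\,t\langle\theta,\gamma_\sigma\rangle\bigr),
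\]
where $t$ ranges over the slab. The diagonal entries of $B_\theta B_\theta^*$ equal $Q^2$. For $\sigma\ne\sigma'$, let $\tau\neq0$ be their difference in $\F_Q$. The exponential factors into a function of $u$ times a function of $u'$, so entry $(\sigma,\sigma')$ has the form
\[
\sum_{u,u'}\xi(\pi(\tau uu'))\,\eta(u)\,\eta'(u'),\qquad |\eta|=|\eta'|=1.
\]
The sign matrix $(\xi(\pi(\tau uu')))_{u,u'}$ has orthogonal rows, hence norm $\sqrt Q$, so this entry has modulus at most $Q^{3/2}$. Summing along a row gives $\|B_\theta\|^2\le2Q^{5/2}$. By Cauchy--Schwarz and Parseval,
\[
|\Sigma_\xi|\le\sqrt{2Q^{5/2}|\mathcal A||\mathcal B|}\le\sqrt{2Q^{5/2}\cdot QH^2\cdot4Q^2H^2}<3Q^{-1/4}I=\frac{3I}{8M^2}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:lines}
From a monotone formula $\Phi$ one can compute in polynomial time an integer $\Pi$ and a \dmc instance whose optimum lies between $\Pi\opt(\Phi)/16$ and $\Pi\opt(\Phi)$.
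\end{theorem}
\begin{proof}
For each point $p$ and variable $y$, create a \emph{cheap} arc $p_y^-\to p_y^+$. For each line $\lambda$, node $a$ of $\mathcal N$, and $0\le t\le T$, create a vertex $(\lambda,a,t)$, and add the arcs $(\lambda,a,t)\to(\lambda,a,t+1)$. If $\lambda$ meets $p$ in column $t$, and the color of this incidence is an arc $a\to a'$ labeled $y$, add
\[
(\lambda,a,t)\to p_y^-\qquad\text{and}\qquad p_y^+\to(\lambda,a',t+1).
\]
Each line gives the demand pair $((\lambda,\text{source},0),(\lambda,\text{sink},T))$. The graph is acyclic. Replace every arc that is not cheap by $\Pi M+1$ parallel paths of length two. Since $\opt(\Phi)\le M$, we may treat these arcs as undeletable.

\step{Upper bound.} Draw $((\sigma,\beta),a,t)$ at $\beta+(t-\frac12)\gamma_\sigma$, and for $p=(t,r)$ draw $p_y^\pm$ at $r$. A path joining the demand pair of $\lambda=(\sigma,\beta)$ has displacement $T\gamma_\sigma$. This is a sum of $2T$ terms $\frac12\gamma_{\sigma_i}$, given by the lines the path uses. So the $\sigma_i$ have mean $\sigma$ and mean square $\sigma^2$, which forces them all to equal $\sigma$. Hence the path never leaves $\lambda$, and its cheap arcs spell the labels of a source-sink path of $\mathcal N$. Deleting the cheap arcs of a satisfying set at every point is therefore a multicut.

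\step{Lower bound.} Suppose a multicut $S$ consists of fewer than $\Pi\opt(\Phi)/16$ cheap arcs. Call a point $p$ \emph{open} if the variables deleted at $p$ do not satisfy $\Phi$. In that case fix a source-sink path $P_p$ of $\mathcal N$ avoiding those labels. Fewer than $\Pi/16$ points are not open. Each lies on at most $Q$ lines, so they account for at most a quarter of all incidences.

Let $R(\lambda,t)$ be the set of nodes $a$ for which $(\lambda,a,t)$ is still reachable from $(\lambda,\text{source},0)$. This set contains the source, never contains the sink, and only grows with $t$, so it changes at most $M$ times. Call $\lambda$ \emph{stable} in a slab if $R(\lambda,t)=R(\lambda,t+1)$ for all columns $t$ of the slab. Each line is unstable in at most a quarter of the slabs. Hence in some slab at least $I/2$ incidences join a stable line to an open point.

For each such incidence, some arc of $P_p$ leaves $R(\lambda,t)$. For an arc $e$, let $\mathcal A_e$ be the stable lines whose reachable set $e$ leaves, and let $\mathcal B_e$ be the open points of the slab with $e\in P_p$. For some $e$, there are at least $I/(2M)$ incidences between $\mathcal A_e$ and $\mathcal B_e$. By Lemma~\ref{lem:mix} one of them has color $e$. The cheap arc it uses is not in $S$, so the head of $e$ becomes reachable on that line. This contradicts stability.
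\end{proof}

\section{Hardness}\label{sec:hard}

It remains to prove a polynomial gap for \mmsa. The variables of our formula will be assertions ``$p(x)=a$'', where $x$ is an assignment to a 3CNF and $p$ is a linear map. A satisfying assignment needs one value for each $p$. We show that if the 3CNF is unsatisfiable, then even polynomially long lists of values can be refuted by a short search.

\subsection{Protocols and fingerprints}

A \textbf{position system} on $\F_2^s$ is an indexed family of $\F_2$-linear maps, called positions, with a probability distribution $\mu$ of full support. A \textbf{list assignment} $\Lambda$ gives each position $p$ a set $\Lambda(p)$ of values. Its \textbf{load} is $\mathbb E_{p\sim\mu}|\Lambda(p)|$. For a hidden vector $x\in\F_2^s$, a \textbf{miss} is a position $p$ with $p(x)\notin\Lambda(p)$.

A \textbf{protocol} is a rooted tree traversed by a player who knows $\Lambda$ but not $x$. At a \emph{choice} node the player picks a child. A \emph{query} node carries a linear map and has one child per output string, and the player is sent to the child given by the map's value at $x$. A node with $d$ children costs $\log d$. The \textbf{cost} of the protocol is the largest total along a root-leaf path, so a protocol of cost $C$ has at most $2^C$ leaves.

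The tree may not depend on $\Lambda$. The player's strategy may, and it need not be efficient. Whenever a description below branches on a condition involving $\Lambda$, the player announces the branch at a choice node.

For $v\in\F_2^s$ and $z$ in a finite field $\F$ of characteristic two, the \textbf{fingerprint} $\fp_z(v)=\sum_{i=1}^sv_iz^i$ is $\F_2$-linear in $v$. Two distinct vectors have the same fingerprint for at most $s$ values of $z$. We need three simple consequences, of which the second is the usual Johnson-type bound.

\begin{lemma}\label{lem:fp}
\leavevmode
\begin{enumerate}[label=(\alph*),nosep]
\item For $D\subseteq\F_2^s$ and uniform $z$, the map $\fp_z$ is injective on $D$ with probability at least $1-|D|^2s/|\F|$.
\item Let the sets $\Lambda(z)\subseteq\F$ have average size at most $g$. Suppose $J=2g/\alpha$ is a positive integer and $|\F|>2gs/\alpha^2$. Then fewer than $J$ vectors $y$ have $\fp_z(y)\in\Lambda(z)$ for at least $\alpha|\F|$ values of $z$.
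\item Give the vectors nonnegative weights of total $Z$, and let $|\F|\ge q^2s$. For some $z$, every fiber of $\fp_z$ has weight at most $Z/q$ once a heaviest vector is removed from it.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is a union bound. For (b), by inclusion-exclusion $J$ such vectors would cover at least $J\alpha|\F|-J^2s/2>g|\F|$ pairs $(z,a)$ with $a\in\Lambda(z)$, which is too many. For (c), sum the products of weights over ordered pairs of distinct vectors in a common fiber. For some $z$ this sum is at most its mean, which is at most $Z^2s/|\F|\le(Z/q)^2$. A fiber of weight $Z'$ whose heaviest vector weighs $Z''$ contributes at least $Z'(Z'-Z'')\ge(Z'-Z'')^2$.
\end{proof}

Suppose $|D|\le N$, where $N$ does not depend on $\Lambda$. By (a), at cost $O(\log N+\log s)$ the player can choose and query a fingerprint that is injective on $D$. We call this \textbf{isolating} $D$. Afterwards at most one member of $D$ agrees with the answer.

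\subsection{Short vectors}

We first find a miss at cost $O(k)$, against load $2^k$, when $x$ has $k^3$ bits. Repeatedly splitting $x$ and paying $O(k)$ at each level would cost $k\log k$. The insight that removes the extra factor is:
\begin{enumerate}[resume*=insights]
\item Start against very short lists, and square their length at each level. Wherever the search stops, its cost is proportional to the logarithm of the list length it has beaten. Such partial successes multiply, so they can be accumulated.
\end{enumerate}
The accumulation is an unbalanced form of the self-composition of monotone formulas used in~\cite{ABMP}.

\begin{lemma}\label{lem:short}
Let $k$ be large and $s\le k^3$. There is a position system on $\F_2^s$ with $2^{O(k)}$ positions and $O(k)$-bit values, and for each linear map $\varphi$ on $\F_2^s$ with at most $k^3$ output bits there is a protocol of cost $O(k)$, each constructible in time $2^{O(k)}$, with the following property.

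Every list assignment of load at most $2^k$ determines a set $D\subseteq\F_2^s$ of size $2^{O(k)}$, independent of $\varphi$, such that a player who knows $\varphi(x)$ finds a miss whenever $\varphi(x)\notin\varphi(D)$.
\end{lemma}
\begin{proof}
Let $b_i=2^i\lceil4\log k\rceil$, and let $R$ be the largest index with $b_R\le k$. For large $k$,
\[
k^3\le8^Rb_R\le k^4\le2^{b_0}.
\]
Pad $x$ with zeros to length $8^Rb_R$. The map $\varphi$ ignores the new coordinates, and we drop them from the members of $D$ at the end. The set of all coordinates is the \emph{block} of level $0$. Each block of level $i<R$ is split into eight equal children, so blocks of level $R$ have $b_R$ coordinates.

\step{Positions.} A \emph{probe} is a pair $e=(B,z)$, where $B$ is a block of level $i<R$ and $z$ lies in the field of size $2^{4b_i}$. Its value is $e(x)=\fp_z(x_B)$ and its \emph{scale} is $b(e)=b_i$. A random probe picks $B$ uniformly among the fewer than $2^{b_0}$ eligible blocks, and then picks $z$ uniformly. A position is obtained by drawing independent random probes until their total scale exceeds $k$. This defines $\mu$. The value of a position is the tuple of values of its probes, and its total scale is at most $2k$.

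A \emph{history} is a prefix of a position together with a value for each of its probes. It is \emph{complete} if the prefix is a whole position. There are at most $2^{9b}$ ways to pick a probe of scale $b$ with a value, and at most $2^{2k}$ sequences of scales. So there are at most $2^{20k}$ histories.

\step{Candidates.} Let $h$ be a history, and draw $p\sim\mu$ conditioned on starting with the probes of $h$. Let $\mass(h)$ be the expected number of tuples in $\Lambda(p)$ that start with the values of $h$. The empty history has mass at most $2^k$, and a complete history has mass $0$ or $1$. For incomplete $h$,
\[
\mass(h)=\mathbb E_e\sum_a\mass(h,(e,a)).
\]
For such $h$ define
\[
\Lambda_h(e)=\{a:\mass(h,(e,a))>2^{-b(e)}\mass(h)\}.
\]
Then $\mathbb E_e[2^{-b(e)}|\Lambda_h(e)|]\le1$. (If $\mass(h)=0$, these lists are all empty.) So for a block $B$ of level $i<R$, the lists $\Lambda_h(B,z)$ have average size at most $2^{b_0+b_i}\le2^{2b_i}$. Put
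\[
D_h(B)=\{y\in\F_2^B:\fp_z(y)\in\Lambda_h(B,z)\text{ for all }z\}.
\]
Lemma~\ref{lem:fp}(b) with $\alpha=1$ gives $|D_h(B)|\le2^{2b_i+1}$. For blocks of level $R$ put $D_h(B)=\F_2^B$, which obeys the same bound. Let $D$ be the union, over all incomplete histories $h$, of $D_h(B)$ for the block $B$ of level $0$. Then $|D|\le2^{O(k)}$.

\step{One descent.} Fix an incomplete history $h$. We show that the player can find a probe $e$ with $e(x)\notin\Lambda_h(e)$, and learn $e(x)$, at cost $O(b(e))$.

Call a linear functional \emph{known} if it is an output bit of $\varphi$ or of a query in the current descent. There will be $O(k^3)$ of these, so naming one costs $O(b_0)$. Call a block $B$ \emph{refuted} if for every $y\in D_h(B)$, some known functional $f$ on $\F_2^B$ has $f(y)\ne f(x_B)$. The block of level $0$ is refuted because $\varphi(x)\notin\varphi(D)$. A block of level $R$ is never refuted, because $x_B\in D_h(B)$. At a refuted block $B$ of level $i$, the player does the following.
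\begin{enumerate}[nosep]
\item For each child $B'$, isolate $D_h(B')$ by a fingerprint of $x_{B'}$. If no candidate of some child matches, that child is refuted; move to it. Otherwise let $y\in\F_2^B$ be the concatenation of the eight matching candidates.
\item If $y\notin D_h(B)$, choose $z$ with $\fp_z(y)\notin\Lambda_h(B,z)$ and query $\fp_z(x_B)$. If the answer is $\fp_z(y)$, stop with $e=(B,z)$.
\item Now some known $f$ on $\F_2^B$ has $f(y)\ne f(x_B)$. Indeed, either $y\in D_h(B)$ and $B$ is refuted, or step 2 supplied such an $f$. Name $f$, write it as a sum of functionals on the eight children, and query these. On some child the answer disagrees with $y$. Its other candidates were excluded in step 1, so it is refuted; move to it.
\end{enumerate}
These steps cost $O(b_{i+1})=O(b_i)$. The descent must stop in step 2 at some level $i<R$, having cost $O(b_0+\dots+b_i)=O(b_i)$. Branches of the tree that reach level $R$ are never used by this strategy, and the protocol ends there.

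\step{Accumulating.} Start with the empty history. While $h$ is incomplete, run a descent and append $(e,e(x))$ to $h$. This multiplies the mass by at most $2^{-b(e)}$. The final total scale lies in $(k,2k]$, so the total cost is $O(k)$ and the final mass is less than $1$. It is therefore $0$, which says that the probes of $h$ form a miss.
\end{proof}

\subsection{Long vectors}

For an assignment with $\ell$ bits we can afford only cost $O(\log\ell)$. We look for an index at which the prefixes of $x$ stop being explained by the lists. An ordinary search inspects too many fingerprints to read them all, but they form a vector of only polylogarithmic length. This leads to the last insight:
\begin{enumerate}[resume*=insights]
\item If the values inspected by a search come from a small candidate set, then very short hashes of them suffice to steer it. If no candidate fits the answers, Lemma~\ref{lem:short} applies.
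\end{enumerate}
The steering borrows from search with noisy answers~\cite{FRPU} and from the weighted majority method~\cite{LW}.

\begin{lemma}\label{lem:long}
Let $m$ be large, and let $\Psi$ be a 3CNF with $\ell=m^m$ variables and between $1$ and $\ell$ clauses. In time $\ell^{O(1)}$ one can construct a position system on $\F_2^\ell$, with $\ell^{O(1)}$ positions and $O(\log\ell)$-bit values, and a protocol of cost $O(\log\ell)$, with the following property. If $\Psi$ is unsatisfiable and $\Lambda$ has load at most $\ell$, the player has a strategy that, for every $x$, finds a miss or a clause falsified by $x$.
\end{lemma}
\begin{proof}
Let $\F$ have characteristic two and $\ell^{12}\le|\F|<2\ell^{12}$. Given $z_1,z_2\in\F$ and a clause $C$, define for $0\le j\le\ell$ the linear map
\[
a_j(x)=\bigl(\fp_{z_1}(x_{\le j}),\ \fp_{z_2}(x_{\le j}),\ \text{the bits of $x_{\le j}$ that occur in $C$}\bigr).
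\]
It depends only on the prefix $x_{\le j}$. Also, $a_j(x)$ is determined by $a_{j-1}(x)$ and $x_j$.

Consider the $m$-ary tree of depth $m$ obtained by repeatedly dividing the interval $[0,\ell]$ into equal parts. Its leaves are the intervals $[j-1,j]$. An \emph{exploration} is a sequence $\omega=(\omega_0,\dots,\omega_{2m})$ of nodes in which $\omega_0$ is the root and every later term is a child of an earlier term. Repetition is allowed. There are at most $(2m^2)^{2m}\le\ell^5$ explorations. For an exploration or a prefix of one, let $H(\omega)$ be the set of endpoints of its nodes and of their children, and let
\[
v_\omega(x)=(a_j(x))_{j\in H(\omega)}.
\]
This vector has $O(m^2\log\ell)$ bits, which is at most $k^3$ for $k=\lceil8\log\ell\rceil$.

\step{Positions.} With probability $1/2$, pick a uniform \emph{outer} position $(j,z)$, where $1\le j\le\ell$ and $z\in\F$. Its value is $\fp_z(x_{\le j})$. Otherwise pick a uniform \emph{context} $(z_1,z_2,C,\omega)$, and draw an \emph{inner} position from that context's own copy of the system of Lemma~\ref{lem:short}, applied to $v_\omega(x)$.

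\step{Choosing $z_1$ and $z_2$.} Suppose $\Psi$ is unsatisfiable and $\Lambda$ has load at most $\ell$. For each $j$, the lists $\Lambda(j,z)$ have average size at most $g=2\ell^2$. Put $\alpha=1/(32\ell^3)$. Let $Y_j$ be the set of $y\in\F_2^j$ with $\fp_z(y)\in\Lambda(j,z)$ for at least $\alpha|\F|$ values of $z$, and let $Y_0$ contain just the empty vector. By Lemma~\ref{lem:fp}(b), $|Y_j|<128\ell^5$. Call $(z_1,z_2)$ \emph{good} if
\begin{enumerate}[label=(G\arabic*),nosep]
\item $\fp_{z_1}$ is injective on $Y_\ell$, and
\item for all $j\ge1$ and $y\in(Y_{j-1}\times\F_2)\setminus Y_j$, some $i\in\{1,2\}$ has $\fp_{z_i}(y)\notin\Lambda(j,z_i)$.
\end{enumerate}
For a uniform pair, (G1) fails with probability at most $2^{14}/\ell\le1/4$, and (G2) fails with probability at most $\ell\cdot256\ell^5\cdot\alpha^2=1/4$. The average load of a context is at most $2\ell$, so for some good pair the average over $C$ and $\omega$ is at most $4\ell$. The player chooses such a pair. Every context with this pair then has load at most $4\ell\cdot\ell\cdot\ell^5\le2^k$.

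\step{Choosing $C$.} The player queries $\fp_{z_1}(x)$. By (G1), at most one $y\in Y_\ell$ matches. The player chooses a clause $C$ falsified by $y$, or any clause if none matches, and queries $a_\ell(x)$. If $x$ falsifies $C$, we are done. Otherwise, writing $A_j=a_j(Y_j)$, we have
\[
a_0(x)\in A_0\qquad\text{and}\qquad a_\ell(x)\notin A_\ell.
\]
It now suffices to find $j$ such that
\begin{equation}\label{eq:flip}
a_{j-1}(x)\in A_{j-1}\qquad\text{and}\qquad a_j(x)\notin A_j,
\end{equation}
and to learn $a_j(x)$. To see this, take $y\in Y_{j-1}$ with $a_{j-1}(y)=a_{j-1}(x)$. Then $a_j(y,x_j)=a_j(x)$, so $(y,x_j)\notin Y_j$. By (G2), one of $(j,z_1)$ and $(j,z_2)$ is a miss, and $a_j(x)$ shows which.

\step{Choosing $\omega$.} For each exploration $\omega$, let $D_\omega$ be the set given by Lemma~\ref{lem:short} for the context $(z_1,z_2,C,\omega)$. Write its members as $u=(u_j)_{j\in H(\omega)}$. Let $\mathcal C$ be the set of pairs $(\omega,u)$ with $u\in D_\omega$, $u_0=a_0(x)$, and $u_\ell=a_\ell(x)$. Then $|\mathcal C|\le\ell^{c_1}$ for an absolute integer constant $c_1$. Put $q=4m^{c_1}$.

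Call a node $[i,j]$ \emph{critical} for $u$ if $u_i\in A_i$ and $u_j\notin A_j$. The root is critical for every pair in $\mathcal C$. An explored critical node that is not a leaf has a critical child.

The player gives each pair in $\mathcal C$ weight $1$ and builds an exploration in $2m$ rounds. At the start of round $r$, the nodes $\omega'=(\omega_0,\dots,\omega_{r-1})$ have been chosen, and the explorations of all remaining pairs begin with $\omega'$. The \emph{view} of a pair is the restriction of $u$ to $H(\omega')$. The weight of a view is the total weight of the pairs having it. Round $r$ is as follows.
\begin{enumerate}[nosep]
\item In a field of size $\Theta(q^2k^3)$, choose $z$ as in Lemma~\ref{lem:fp}(c) for the weighted views. Query $\fp_z(v_{\omega'}(x))$, and discard all pairs whose view has a different fingerprint.
\item Let $\hat u$ be a heaviest remaining view. Multiply by $q$ the weight of every remaining pair whose view is not $\hat u$.
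\item Take a deepest node of $\omega'$ that is critical for $\hat u$, and choose a child of it that is critical for $\hat u$ as $\omega_r$. If that node is a leaf, or no pairs remain, choose any legal $\omega_r$. Discard all pairs whose exploration does not continue with $\omega_r$.
\end{enumerate}
As $q$ and $k$ are $m^{O(1)}$, a round costs $O(\log m)$. All rounds together cost $O(m\log m)=O(\log\ell)$.

By the choice of $z$, each round at most doubles the total weight. A pair $(\omega,u)$ that survives to the end thus has weight at most $2^{2m}\ell^{c_1}=q^m$. So its view was $\hat u$ in at least $m$ of the $2m$ rounds. Each of those rounds increases the depth of the deepest explored node critical for $u$, unless that depth is already $m$. Hence $\omega$ contains a leaf that is critical for $u$.

\step{Finishing.} Let $\omega$ be the exploration that was built. The player isolates $D_\omega$ by a fingerprint of $v_\omega(x)$. This fingerprint, the fingerprints from the $2m$ rounds, and the entries $a_0(x)$ and $a_\ell(x)$ are all linear functions of $v_\omega(x)$ with known values. At most one $u\in D_\omega$ agrees with all of them.

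If such a $u$ exists, then $(\omega,u)$ lies in $\mathcal C$ and was never discarded. The player chooses a leaf $[j-1,j]$ of $\omega$ critical for $u$, and queries $a_{j-1}(x)$ and $a_j(x)$. If the answers are $u_{j-1}$ and $u_j$, then \eqref{eq:flip} holds and the player has a miss.

In every other case, let $\varphi$ be the concatenation of all these linear functions of $v_\omega(x)$, including the last two queries if they were made. It has $O(\log\ell)\le k^3$ output bits, it is determined by the current node of the protocol, and $\varphi(v_\omega(x))\notin\varphi(D_\omega)$. Lemma~\ref{lem:short} now finds a miss among the inner positions, at cost $O(k)=O(\log\ell)$.

Apart from the $2m$ rounds and this last call, there are $O(1)$ moves, each of cost $O(\log\ell)$. The available choices and the query at each node are computable from $\Psi$ and the path to the node. All fields have size $\ell^{O(1)}$ and can be built by exhaustive search. So the whole tree can be constructed in time $\ell^{O(1)}$.
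\end{proof}

\subsection{Polynomial inapproximability}

We turn the protocol into a formula in the manner of Karchmer and Wigderson~\cite{KW}. Since all queries are linear, impossible sequences of answers can be recognized efficiently.

\begin{theorem}\label{thm:mmsa}
From $\Psi$ as in Lemma~\ref{lem:long}, one can compute in time $\ell^{O(1)}$ a monotone formula $\Phi$ and an integer $P$ such that $\opt(\Phi)\le3P$ if $\Psi$ is satisfiable, and $\opt(\Phi)>\ell P$ otherwise.
\end{theorem}
\begin{proof}
Extend every leaf of the protocol by a choice of a position or a clause, followed by a query of that position or of that clause's variables. The tree still has size $\ell^{O(1)}$. Form $\Phi_0$ by making choice nodes AND gates and query nodes OR gates. The answers on the way to a leaf give a system of linear equations in $x$. If Gaussian elimination shows it to be inconsistent, the leaf is \emph{false}. Otherwise, a clause leaf is \emph{true} or \emph{false} according to whether the last answer satisfies the clause, and a leaf for position $p$ with last answer $a$ is the variable $(p,a)$. A set of variables is then the same thing as a list assignment.

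If $x$ satisfies $\Psi$, take $\Lambda(p)=\{p(x)\}$ for all $p$. By induction from the leaves, every node that can be reached with hidden vector $x$ is true. So $\Lambda$ satisfies $\Phi_0$.

Now let $\Psi$ be unsatisfiable, and suppose some $\Lambda$ of load at most $\ell$ satisfies $\Phi_0$. Walk down from the root, following the strategy of Lemma~\ref{lem:long} at AND gates and taking a true child at OR gates. Every node visited is true, so it has a true leaf below it and its equations are consistent. Thus the walk is the strategy's play against some actual $x$, and it ends in a miss or a falsified clause. Its leaf is then false, a contradiction.

Finally, let $P$ be the number of positions. Replace each variable $(p,a)$, in all its occurrences, by the AND of its own $\lceil\mu(p)P\rceil$ new variables. Replace \emph{true} everywhere by one further variable, and \emph{false} everywhere by the AND of $\ell P+1$ further variables. Call the result $\Phi$. If $\Psi$ is satisfiable then $\opt(\Phi)\le2P+1$. A satisfying set of size at most $\ell P$ cannot switch on \emph{false}, so it yields a list assignment of load at most $\ell$ that satisfies $\Phi_0$. This is impossible if $\Psi$ is unsatisfiable.
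\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that \gmr and \imr are NP-hard to approximate within $n^c$. This holds even if the weights are integers in $\{1,\dots,n\}$ and all broken cycles have deficit $1$. Likewise, \mmsa and \dmc are NP-hard to approximate within $N^c$ on instances of size $N$.
\end{theorem}
\begin{proof}
Any 3CNF can be padded with unused variables to the form required by Lemma~\ref{lem:long}, with $\ell$ polynomial in its size. Theorem~\ref{thm:mmsa} gives an \mmsa instance with gap $\ell/3$. Theorem~\ref{thm:lines} gives a \dmc instance with gap $\ell/48$, and Theorem~\ref{thm:dag} preserves this gap. All three instances have size at most $\ell^{c_2}$ for an absolute constant $c_2$. Take $c=1/(2c_2)$.
\end{proof}

\begin{remark}\label{rem:kappa}
Fan et al.~\cite[Section 6.2]{FGRSV} state an $O(\kappa\log n)$-approximation, where $\kappa$ is the number of distinct positive deficits. Our instances have $\kappa=1$, so that bound would imply $\mathrm P=\mathrm{NP}$. The gap in their analysis is the use of $O(\log n)$ as the ratio of greedy hitting set. That ratio is logarithmic in the number of sets, which here is the number $N_{\rm br}$ of broken cycles and can be exponential in $n$. Their argument gives the ratio $O(\kappa(1+\log N_{\rm br}))$.
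\end{remark}

\section{Approximation for Bounded Weights}\label{sec:bounded}

Fix $L\ge2$, and restrict to integer weights in $\{1,\dots,L+1\}$. A broken cycle then has at most $L$ light edges. We show that $L$ is the exact threshold for both versions.

\subsection{$L$-approximation}

For \imr, Theorem~\ref{thm:old} already gives ratio $L$. For \gmr we adapt Krivelevich's rounding for triangle covers~\cite{Kri}.

\begin{theorem}
With weights in $\{1,\dots,L+1\}$, \gmr has a polynomial time $L$-approximation.
\end{theorem}
\begin{proof}
Minimize $\sum_ex_e$ subject to $x\ge0$ and $\sum_{e\in C}x_e\ge1$ for each of the $O(n^{L+1})$ broken cycles $C$. Let $\nu$ be the optimum. We find a regular cover of size at most $L\nu$. If some $x_e\ge1/L$, take $e$ and recurse on $G-e$, whose optimum is at most $\nu-1/L$.

Otherwise every broken cycle has exactly $L+1$ edges, all in the support of $x$. Its light edges then have weight $1$ and its heavy edge has weight $L+1$. So the support edges of weight $1$ form a cover, and so do those of weight $L+1$. If $y$ is an optimal dual solution, complementary slackness gives $\sum_{C\ni e}y_C=1$ for each support edge $e$. Summing, the support has $(L+1)\nu$ edges. The smaller of the two covers has at most $(L+1)\nu/2\le L\nu$ edges.
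\end{proof}

\subsection{A matching lower bound}

\begin{theorem}
Assume UGC and $\mathrm{NP}\not\subseteq\mathrm{BPP}$. For every $\eps>0$, neither \gmr nor \imr has a polynomial time $(L-\eps)$-approximation, even if all weights are $1$ or $L+1$.
\end{theorem}
\begin{proof}
Take an $L$-uniform hypergraph with $N$ vertices, $M\ge1$ hyperedges, and vertex cover number $\tau$. Order each hyperedge as $e=(e_1,\dots,e_L)$. Fix a small $\eta>0$, let $\Delta$ be the least power of $8$ with $\Delta^{1/3}\ge2LMN/\eta$, and put $K=\Delta^{2/3}$. Theorem~\ref{thm:girth} gives a $\Delta$-regular graph $\Gamma=(V,F)$ of polynomial size and girth greater than $2L$.

Give each edge of $\Gamma$ weight $1$, and label it by an independent uniform vertex of the hypergraph. Call a path of $L$ edges \emph{marked} if its labels form a hyperedge. Obtain $G$ by joining the ends of each marked path with an edge of weight $L+1$. By the girth bound, $G$ is simple, and its broken cycles are exactly the marked paths, each closed by its own new edge.

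Consider any table $h$ of numbers $h_e(p)\in\{1,\dots,L\}$, indexed by hyperedges $e$ and vertices $p\in V$. For $pp'\in F$, selecting from each $e$ the element $e_i$ with $i=\min(h_e(p),h_e(p'))$ gives a vertex cover of the hypergraph. Say $h$ \emph{catches} $pp'$ if the label of $pp'$ lies in this cover. For fixed $h$, edges are caught independently, each with probability at least $\tau/N$. By Hoeffding's inequality and a union bound, except with probability $(L^{M|V|}+1)\exp(-\eta^2\Delta|V|/N^2)<1/3$, both of the following hold:
\begin{enumerate}[nosep]
\item At most $(\tau+\eta)|F|/N$ edges have their label in a fixed minimum vertex cover.
\item Every table catches at least $(\tau-\eta)|F|/N$ edges.
\end{enumerate}
The edges in the first item form a light cover.

Conversely, let $S$ be a regular cover. Put $V_{e,0}=V$. Let $V_{e,i}$ be the set of vertices joined to $V_{e,i-1}$ by at least $K$ edges of $F\setminus S$ labeled $e_i$. Call $p$ \emph{exceptional} if $p\in V_{e,L}$ for some $e$. Such a $p$ starts at least $K^L$ walks in $\Gamma-S$ labeled $e_L,\dots,e_1$. These labels are distinct and the girth exceeds $2L$, so the walks are marked paths with distinct far ends. Their heavy edges must all lie in $S$. Hence there are at most $2|S|/K^2$ exceptional vertices, and they touch at most $2\Delta|S|/K^2\le\eta|S|$ edges of $\Gamma$.

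Let $h_e(p)$ be the least $i$ with $p\notin V_{e,i}$, or $L$ if there is none. Consider an edge outside $S$ that is caught by $h$ and has no exceptional end. For some $e$, and some naming $p,p'$ of its ends, its label is $e_i$ with $i=h_e(p)\le h_e(p')$. Then $p'\in V_{e,i-1}$ and $p\notin V_{e,i}$, so each pair $(p,e)$ accounts for fewer than $K$ such edges. In total there are at most $KM|V|\le\eta|F|/N$ of them. The second item now gives
\[
(1+\eta)|S|\ge(\tau-2\eta)|F|/N.
\]
So both optima equal $(1\pm O(\eta))\tau|F|/N$. Taking $\eta$ small enough and applying Theorem~\ref{thm:vc} completes the proof.
\end{proof}

\section{Conclusion}

We showed that graph metric repair is NP-hard to approximate within a fixed power of $n$, in contrast with the logarithmic ratio available on complete graphs. For bounded integer weights we found the exact threshold under UGC. Our exponent $c$ is small, and the optimal exponent remains open. Since directed multicut has an $\tilde O(n^{11/23})$-approximation~\cite{AAC}, hardness within $n^{1-\eps}$ would need a different route. It would be just as interesting to find an $n^{1-\eps}$-approximation.

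\end{document}
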